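\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,fullpage}
\usepackage[colorlinks]{hyperref}

\def\G{{\bf G}}
\def\bH{{\bf H}}
\def\bN{{\bf N}}
\def\cG{\mathcal G}
\def\cL{\mathcal L}
\def\cS{\mathcal S}
\def\cR{\mathcal R}
\def\cK{\mathcal K}
\def\cI{\mathcal I}
\def\hM{\widehat M}
\def\id{\mathrm{id}}

\begin{document}

\title{A Gleason--Yamabe theorem for Kac algebras with a finite summand}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a second countable locally compact quantum group with trivial scaling group, for instance a Kac algebra. Suppose that its von Neumann algebra has a non-zero finite direct summand or, equivalently, that its reduced ${\bf C}^*$-algebra has a non-zero centre. We prove that some open subgroup of $\G$ has a quotient with compact kernel which is a Lie group, twisted by a dual $2$-cocycle on a compact subgroup. In particular, if $\G$ has no compact quantum subgroup other than the trivial one, it contains an ordinary connected Lie group as an open subgroup. If the dual of $\G$ satisfies the same hypothesis, the Lie group can be chosen to be a finite extension of $\mathbb R^n$.
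\end{abstract}

\keywords{Kac algebras, locally compact quantum groups, Hilbert's fifth problem, cocycle twists}
\maketitle

\section{Introduction}
\label{intro}

\subsection{}
A locally compact quantum group (\cite{KV1}, \cite{KV2}) whose von Neumann algebra is commutative is a locally compact group; this is the operator algebraic form of Weil's converse to Haar's theorem (see \cite{ES}). Together with the solution of Hilbert's fifth problem (\cite{G}, \cite{Y}, \cite{MZ}), it leads from measure theory to differential geometry: such an object has an open subgroup which is a Lie group modulo a compact normal subgroup. No comparable structure theory is available for quantum groups, even for Kac algebras. For algebraic quantum groups, the problem of finding one is raised in \cite{LVD}.

\subsection{}
In \cite{E}, M. Enock showed that central elements suffice to produce classical geometry. A measured quantum groupoid with a central basis gives a continuous field of ${\bf C}^*$-algebras (\cite{E}, 6.1). It is a field of quantum groups if the basis is central in the dual too (\cite{E}, 8.5), and a locally compact groupoid if the whole algebra is commutative (\cite{E}, 7.1).

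In these results the coproduct is prescribed on the basis. The centre of a quantum group is harder to handle: it comes with no such rule, and in general the coproduct does not map it into its own tensor square. We show that the existence of one non-zero continuous central element nevertheless forces a Lie group to appear.

\subsection{}
Open subgroups, quotients with compact kernel and the twisted groups $\cG_\Omega$ are defined in \ref{open} and \ref{twist}. For ordinary groups, the first two notions have their usual meaning.

\medskip\noindent
{\bf Theorem} (\ref{main}). {\it Let $\G$ be a second countable locally compact quantum group with trivial scaling group, such that $L^\infty(\G)$ has a non-zero finite direct summand or, equivalently, such that $C_0(\G)$ has a non-zero centre. Then there exist an open subgroup $\bH$ of $\G$, a Lie group $\cG$ with finitely many connected components, and a dual $2$-cocycle $\Omega$ on a compact subgroup of $\cG$, such that $\cG_\Omega$ is a quotient of $\bH$ with compact kernel.}

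\medskip
No type I, amenability or smoothness assumption is made. If $\G$ has no non-trivial compact quantum subgroup, it has an open subgroup which is an ordinary connected Lie group (\ref{nocompact}). If both $\G$ and its dual satisfy the hypothesis, $\cG$ can be chosen of the form $\mathbb R^n\rtimes F$ with $F$ finite (\ref{selfdual}). This is a quantum version of the Pontryagin--van Kampen structure theorem.

\subsection{}
When $\G$ is a group, the statement is the Gleason--Yamabe theorem, which we use in the last step. When $\G$ is the dual of a group $\Lambda$, the hypothesis says that $\Lambda$ has a conjugation invariant compact neighbourhood of the identity \cite{Ta}. The conclusion then belongs to the structure theory of Iwasawa \cite{I} and Grosser--Moskowitz \cite{GM}; see \ref{examples}. The closest earlier result on general quantum groups seems to be that of Fima \cite{F}: if $L^\infty(\G)$ is a finite factor, then $\G$ is compact. Twists of groups along abelian subgroups were constructed in \cite{R} and \cite{EV}.

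We do not treat quantum groups with a non-trivial scaling group. Nor do we claim that the compact kernel is a normal quantum subgroup.

\subsection{}
The main tool is a theorem on random walks (\ref{trap}), which takes the place of Yamabe's subgroup trapping lemma. We apply it first to small compact subgroups, and then to a state, built from a relative tensor product, which measures non-commutativity near the identity.

Several ideas are borrowed. The decomposition according to the first jump in \ref{trap} was suggested by Tsirelson's work on unitary Brownian motions \cite{Ts}, and the tail estimate there is that of Hoffmann-J\o rgensen \cite{HJ}. The end of \ref{gap} follows the classical use of the Peter--Weyl theorem. Proposition \ref{support} is related to the amenability of unitarily braided categories \cite{LR}, and ends with an argument of Connes \cite{C}. That commutativity makes a braiding symmetric was observed by Schauenburg \cite{S} for braided Hopf algebras. The passage from a symmetry to a twist in \ref{sym} is modelled on Etingof and Gelaki \cite{EG}.

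\subsection{}
Chapter \ref{pr} fixes the notation and states the known results that we use. Chapter \ref{central} derives from the hypothesis a central distance function on $\G$. Chapter \ref{trapping} contains the trapping theorem. In chapter \ref{types}, we study the adjoint representation near a suitable compact subgroup. The Lie group is constructed in chapter \ref{lie}, and chapter \ref{cons} gives consequences and examples.

\section{Preliminaries}
\label{pr}
This chapter collects what we need about quantum groups (\ref{lcqg}), their representations (\ref{reps}), open subgroups (\ref{open}) and twists (\ref{twist}). All Hilbert spaces and preduals are separable.

\subsection{Locally compact quantum groups (\cite{KV1}, \cite{KV2}, \cite{K})}
\label{lcqg}
Let $\G=(M,\Gamma)$ be a locally compact quantum group, with left Haar weight $\varphi$, modular group $\sigma_t$ and GNS space $L^2(\G)$. Let $W\in M\otimes\hM$ be its multiplicative unitary. The coproducts of $\G$ and of its dual are
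\[\Gamma(x)=W^*(1\otimes x)W,\qquad \widehat\Gamma(y)=W(y\otimes 1)W^* .\]
(Our $\widehat\Gamma$ is opposite to that of \cite{KV2}.) Thus $(\Gamma\otimes\id)(W)=W_{13}W_{23}$ and $(\id\otimes\widehat\Gamma)(W)=W_{12}W_{13}$. The modular conjugations satisfy $(\widehat J\otimes J)W(\widehat J\otimes J)=W^*$. The unitary antipodes $R(x)=\widehat Jx^*\widehat J$ and $\widehat R(y)=Jy^*J$ satisfy $(R\otimes\widehat R)(W)=W$.

We always assume that the scaling group is trivial. The antipode is then $R$, and $\Gamma\sigma_t=(\id\otimes\sigma_t)\Gamma$.

We write $A\subset M$ and $A^u$ for the reduced and universal ${\bf C}^*$-algebras, and $\epsilon$ for the counit of $A^u$. The universal versions of $\Gamma$, $R$ and $W\in M(A^u\otimes\widehat A)$ keep their names, and an element of $M(A^u)$ has the same name as its image in $M$. The predual $M_*$ is an ideal of the convolution algebra $(A^u)^*$.

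\subsection{Representations}
\label{reps}
A representation of $\G$ on $H$ is a unitary $U\in M\otimes B(H)$ such that $(\Gamma\otimes\id)(U)=U_{13}U_{23}$. It lifts uniquely to $M(A^u\otimes K(H))$, with the same intertwiners. For $\mu\in(A^u)^*$ and $\xi,\eta\in H$, we put
\[U(\mu)=(\mu\otimes\id)(U),\qquad \Psi_\xi=U(1\otimes\xi),\qquad U[\xi,\eta]=(1\otimes\eta)^*\Psi_\xi .\]
Then $R(U[\xi,\eta])=U[\eta,\xi]^*$. The tensor product is $U\otimes U'=U_{12}U'_{13}$. If $t$ denotes the transposition, the conjugate $\overline U=(R\otimes t)(U)$ is a representation on $\overline H$, and $\overline U[\overline\xi,\overline\eta]=U[\xi,\eta]^*$.

We call $U$ \emph{square-integrable} if it is contained in a multiple of $W$. Its coefficients then belong to $A^u$. Such representations are the normal representations of $\hM$; their tensor products and conjugates are given by $\widehat\Gamma$ and $\widehat R$.

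Representations $\theta$ of $A^u$ are assumed non-degenerate, and we write $U^\theta=(\theta\otimes\id)(U)$. By \cite{K}, every unitary $X$ with $(\id\otimes\widehat\Gamma)(X)=X_{12}X_{13}$ is equal to $W^\theta$ for a unique $\theta$. Hence, if $\theta_1$ and $\theta_2$ have commuting ranges, there is a representation $\theta_1*\theta_2$, with values in the von Neumann algebra which they generate, such that
\[U^{\theta_1*\theta_2}=U^{\theta_1}U^{\theta_2}\]
for $U=W$. Since $U\otimes W$ is a multiple of $W$, this formula holds for all $U$.

\subsection{Open subgroups and quotients with compact kernel (\cite{KKS})}
\label{open}
A quantum group $\bH=(M_\bH,\Gamma_\bH)$ is an \emph{open subgroup} of $\G$ if there is a normal surjective $*$-homomorphism $M\to M_\bH$ intertwining the coproducts. By (\cite{KKS}, section 4), the open subgroups are the algebras $zM$, where $z$ is a non-zero central projection such that $\Gamma(z)(z\otimes1)=\Gamma(z)(1\otimes z)=z\otimes z$. They inherit the scaling group of $\G$. By (\cite{KKS}, 3.6), the dual algebra $\hM_\bH$ is the weak closure of $W(zM_*)$; it is a unital subalgebra of $\hM$, and carries the restriction of $\widehat\Gamma$.

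We say that ${\bf Q}$ is a \emph{quotient of $\bH$ with compact kernel} if the dual of ${\bf Q}$ is an open subgroup of the dual of $\bH$. Equivalently (\cite{KKSo}, section 3), $M_{\bf Q}$ embeds in $M_\bH$, compatibly with the coproducts and the Haar weights. For groups, this means that ${\bf Q}$ is the quotient of $\bH$ by a compact normal subgroup.

\subsection{Lemma}
\label{lemopen}
{\it A non-zero central projection $z\in M$ such that $R(z)=z$ and $\Gamma(z)\geq z\otimes z$ defines an open subgroup.}

\begin{proof}
We have $(1\otimes(1-z))W(z\otimes z)=0$. Conjugating by $\widehat J\otimes J$ and taking adjoints gives $(1\otimes z)W(z\otimes(1-z))=0$, that is, $\Gamma(z)(z\otimes(1-z))=0$. So $\Gamma(z)(z\otimes 1)=z\otimes z$. The other identity follows by applying $R$.
\end{proof}

\subsection{Twisted groups}
\label{twist}
Let $\cG$ be a locally compact group, $\cL(\cG)$ its von Neumann algebra, and $\Gamma_\cG$ the coproduct given by $\Gamma_\cG(\lambda_g)=\lambda_g\otimes\lambda_g$. A \emph{dual $2$-cocycle} on a compact subgroup $K$ is a unitary $\Omega\in\cL(K)\otimes\cL(K)$ such that
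\[(\Omega\otimes1)(\Gamma_K\otimes\id)(\Omega)=(1\otimes\Omega)(\id\otimes\Gamma_K)(\Omega).\]
We normalize it to act as $1$ when one of its legs is in the trivial representation. By De Commer's theorem \cite{DC}, conjugating the coproduct of any locally compact quantum group by a unitary $2$-cocycle gives a locally compact quantum group. We denote by $\cG_\Omega$ the quantum group whose dual is $(\cL(\cG),\Omega\Gamma_\cG(\cdot)\Omega^*)$.

We shall also use the following classical results.

(a) A cocommutative locally compact quantum group is of the form $(\cL(\cG),\Gamma_\cG)$, and $\cG$ is its group of group-like unitaries \cite{ES}. A von Neumann subalgebra $P\subset\cL(\cG)$ such that $\Gamma_\cG(P)\subset P\otimes P$ is the von Neumann algebra of a closed subgroup \cite{TT}.

(b) A rigid tensor ${\bf C}^*$-category with simple unit and a unitary symmetry is equivalent to the category of finite-dimensional representations of a compact group $K$. The symmetry becomes the graded flip, for the grading given by a central element $k\in K$ with $k^2=1$ (\cite{DR}; see also \cite{Mu}).

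(c) Every compact subgroup of a locally compact group is contained in an open almost connected subgroup. An almost connected group has a compact normal subgroup with Lie quotient (\cite{Y}, \cite{MZ}).

\section{Central vectors}
\label{central}
We express the hypothesis of the theorem as the existence of an invariant vector for the adjoint representation (\ref{equiv}). Such a vector defines a compact subgroup, and a central function which measures the distance to it (\ref{distance}). We then show that the neighbourhoods of this subgroup have non-zero Haar measure (\ref{support}).

\subsection{Definitions}
\label{YD}
A \emph{Yetter--Drinfeld module} $(H,U,\pi)$ consists of a representation $U$ of $\G$ and a representation $\pi$ of $A^u$, both on $H$, such that $V=W^\pi$ satisfies
\begin{equation}\label{yd1}
U_{12}W_{13}V_{23}=V_{23}W_{13}U_{12}.
\end{equation}
This says that $V$ intertwines two representations of $\G$, so it also holds with the first leg in $M(A^u)$. Slicing the third leg gives
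\begin{equation}\label{yd2}
U\,(\id\otimes\pi)\Gamma(a)=(\id\otimes\pi)\Gamma^{op}(a)\,U\qquad(a\in M(A^u)).
\end{equation}
Direct sums of Yetter--Drinfeld modules are Yetter--Drinfeld modules. So is the tensor product $(U\otimes U',(\pi\otimes\pi')\Gamma^{op})$, by two applications of \eqref{yd1}. So is the conjugate $(\overline U,t\circ\pi\circ R)$, as one sees by applying $R\otimes t\otimes\widehat R$ to \eqref{yd1}.

By \eqref{yd2}, the unitary $\cR=U^\pi$ on $H\otimes H$ satisfies
\begin{equation}\label{braid}
U_{01}U_{02}\cR_{12}=\cR_{12}U_{02}U_{01}.
\end{equation}
In other words, if $\Sigma$ is the flip, $\cR\Sigma$ commutes with $U\otimes U$.

A vector $g\in H$ is \emph{central} if $\pi(a)g=\epsilon(a)g$ for all $a$. We write $Z(H)$ for the space of central vectors. For $g\in Z(H)$, we have $\cR(g\otimes\xi)=g\otimes\xi$, and
\begin{equation}\label{yd3}
V_{23}^*(\Psi_g)_{12}=W_{13}(\Psi_g)_{12}W_{13}^*,\qquad \Psi_g\,a=(\id\otimes\pi)\Gamma^{op}(a)\,\Psi_g .
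\end{equation}
Consequently, $U[g,g']$ is central in $M(A^u)$ when $g$ and $g'$ are central.

\subsection{Lemma}
\label{traces}
{\it Let $\omega$ be a tracial state on $A^u$, and $(H,U,\pi)$ a Yetter--Drinfeld module.
\newline
(i) $U(\omega)$ maps $Z(H)$ into itself.
\newline
(ii) If $\omega\in M_*$ and $p\in\pi(A^u)'$, then $(\omega\otimes\id)(U^*(1\otimes p)U)\in\pi(A^u)'$.}

\begin{proof}
Let $(\theta,\xi)$ be the GNS construction of $\omega$, and $J_\omega$ its canonical conjugation. Then $\theta'(a)=J_\omega\theta(R(a))^*J_\omega$ is a representation commuting with $\theta$, and $\theta'(a)\xi=\theta(R(a))\xi$. Since $R(W[\eta,\eta'])=W[\eta',\eta]^*$, the unitary $Y=W^{\theta'}$ satisfies
\begin{equation}\label{tracevector}
Y(\xi\otimes\eta)=(W^\theta)^*(\xi\otimes\eta),\qquad Y^*(\xi\otimes\eta)=W^\theta(\xi\otimes\eta).
\end{equation}
As $Y$ commutes with $m\otimes1$ for $m\in\theta(A^u)''$, we get
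\[(\omega\otimes\id)(W^\theta(m\otimes1)(W^\theta)^*)=\omega(m)1=(\omega\otimes\id)((W^\theta)^*(m\otimes1)W^\theta).\]
Applying $\omega$ to the first leg of \eqref{yd3} now gives (i). For (ii), formula \eqref{yd1} shows that $T=U^*(1\otimes p)U$ commutes with $W_{13}V_{23}$. So $W_{13}^*T_{12}W_{13}=V_{23}T_{12}V_{23}^*$, and we apply $\omega$ to the first leg again.
\end{proof}

\subsection{Proposition}
\label{equiv}
{\it The following conditions are equivalent:
\newline
(i) $M$ has a non-zero finite direct summand, that is, a normal tracial state;
\newline
(ii) some square-integrable Yetter--Drinfeld module has a non-zero central vector;
\newline
(iii) the centre of $A$ is not zero.
\newline
If they hold, then $\varphi$ is a trace, the finite part of $M$ is an open subgroup, and they hold for every open subgroup of $\G$.}

\begin{proof}
Assume (i). Put $Y=(J\otimes J)W^*(J\otimes J)$; this is $W^{\theta'}$ for $\theta'(a)=JR(a)^*J$. So $V=WY$ is of the form $W^\pi$. Conjugating the pentagonal equation by $\widehat J\otimes J\otimes J$ gives $W_{12}Y_{23}=Y_{23}W_{13}W_{12}$. Therefore
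\[W_{12}W_{13}V_{23}=W_{23}W_{12}Y_{23}=V_{23}W_{13}W_{12},\]
and $(L^2(\G),W,\pi)$ is a Yetter--Drinfeld module. The vector of the positive cone which represents a tracial state satisfies \eqref{tracevector}, so it is central. This proves (ii).

If $f$ is as in (ii), then $U[f,f]$ is a central element of $A$. Its restriction to any open subgroup $\bH$ is non-zero, because $\hM_\bH$ contains $1$. So (iii) holds for $\G$ and for $\bH$.

Assume (iii). Take a non-zero central element $y=(c-2\alpha)_+$, with $c\in A^+$ central and $\alpha>0$. There is $a\in A^+$ with $\varphi(a)<\infty$ and $\|a-c\|\leq\alpha$. Then $\alpha y\leq ya\leq\|y\|a$, so $\varphi(y)<\infty$.

The unitary $X=W^*(\sigma_t\otimes\id)(W)$ satisfies $(\Gamma\otimes\id)(X)=X_{23}$. Hence $(\sigma_t\otimes\id)(W)=W(1\otimes D^{it})$ for a positive non-singular operator $D$. Let $\xi$ be entire for $D^{it}$, let $(e_j)$ be an orthonormal basis, and put $a_j=W[\xi,e_j]$. Then $\sigma_{i/2}(a_j)=W[D^{-1/2}\xi,e_j]$. Since $W$ and $\overline W$ are unitary,
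\[\varphi(y)\|\xi\|^2=\sum_j\varphi(ya_j^*a_j)=\sum_j\varphi\big(y\,\sigma_{i/2}(a_j)\sigma_{i/2}(a_j)^*\big)=\varphi(y)\|D^{-1/2}\xi\|^2 .\]
So $D=1$, the weight $\varphi$ is a trace, and $\varphi(y\,\cdot)$ is a finite normal trace. This proves (i).

Finally, convolution and $R$ preserve finite normal traces. So \ref{lemopen} applies to the unit of the finite part of $M$.
\end{proof}

An open subgroup of an open subgroup is open. To prove the theorem, we may therefore replace $\G$ by its finite part. \emph{Until the end of \ref{shrink}, we assume that $M$ is finite.}

\subsection{The distance function and the stabilizer}
\label{distance}
Let $f$ be a central unit vector in a square-integrable Yetter--Drinfeld module. We put
\[u=U[f,f]\in A^u,\qquad d=|\Psi_f-1\otimes f|=(2-u-u^*)^{1/2}.\]
Both elements are central. We have $R(d)=d$ and $|1-u|\leq d$, and $|u|\geq1/2$ wherever $d\leq1$.

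If $\theta=\theta_1*\theta_2$, the operators $\theta(d)$, $\theta_1(d)$ and $\theta_2(d)$ commute, because $d$ is central. Moreover,
\[(U^\theta-1)(1\otimes f)=U^{\theta_1}(U^{\theta_2}-1)(1\otimes f)+(U^{\theta_1}-1)(1\otimes f),\]
and the moduli of these three terms are $\theta(d)$, $\theta_2(d)$ and $\theta_1(d)$. Testing on joint approximate eigenvectors gives the \emph{triangle inequality}
\begin{equation}\label{triangle}
|\theta_1(d)-\theta_2(d)|\leq(\theta_1*\theta_2)(d)\leq\theta_1(d)+\theta_2(d).
\end{equation}

Let $\kappa$ be the quotient map of $A^u$ by the closure of $dA^u$. Then $\kappa(u)=1$, and both $R$ and, by \eqref{triangle}, $\Gamma$ pass to the quotient. The quotient is thus the algebra $C(\bN_f)$ of a compact quantum group, the \emph{stabilizer} of $f$. Its antipode is induced by $R$, so its Haar state is a trace. As $d$ is central, a state $h$ of $A^u$ factors through $C(\bN_f)$ if and only if $h(u)=1$, that is, if and only if $U(h)f=f$.

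\subsection{Bimodules}
\label{bimod}
Let $L$ be a Hilbert $M$-bimodule. The formulas $\theta_l(a)\zeta=a\zeta$ and $\theta_r(a)\zeta=\zeta R(a)$ define commuting representations of $A^u$. We put $\theta_L=\theta_r*\theta_l$. For any representation $U$, the coefficient of $(U^{\theta_r})^*$ at $(\xi,\eta)$ is right multiplication by $U[\xi,\eta]$. So, for $\zeta\in L$ and an orthonormal basis $(e_i)$ of $H$,
\begin{align}
(U^{\theta_L}-1)(\zeta\otimes\xi)&=U^{\theta_r}\sum_i\big(U[\xi,e_i]\zeta-\zeta U[\xi,e_i]\big)\otimes e_i,\label{comm}\\
\big(U^{\theta_L}(\zeta\otimes\xi)\,\big|\,\zeta\otimes\xi'\big)&=\sum_i\big(U[\xi,e_i]\zeta\,\big|\,\zeta U[\xi',e_i]\big).\label{comm2}
\end{align}

\subsection{Proposition}
\label{support}
{\it With the notations of \ref{distance}, the spectrum of $d$ in $M$ contains $0$.}

\begin{proof}
Let $\omega$ be a normal tracial state, with trace vector $\xi\in L^2(\G)$, and write $r(m)=Jm^*J$. We construct vectors in the coarse bimodule which almost commute with all the elements $U[f,\eta]$.

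Add a trivial summand: $H'=H\oplus{\bf C}$, $U'=U\oplus1$ and $f'=(f\oplus1)/\sqrt2$. For a self-adjoint $x\in B(H')$, put $b=\Psi_{f'}^*(1\otimes x)\Psi_{f'}\in M$. Every $U[f,\eta]$ is a linear combination of such elements. Write
\[U'^*(1\otimes x)\Psi_{f'}=b\otimes f'+v,\qquad\text{where }(1\otimes f')^*v=0,\ \|v\|\leq\|x\|.\]
The unitary $c=\cR\Sigma$ of $H'\otimes H'$ commutes with $U'\otimes U'$, and $c^*(f'\otimes\eta)=\eta\otimes f'$. On $H'^{\otimes n}$, let $c_i$ be $c$ acting on the factors $i$ and $i+1$, and let $x_n$ be $x$ acting on the last factor. Put
\[C_i=c_i^*\cdots c_{n-1}^*,\qquad X_n=\frac1n\sum_{i=1}^nC_ix_nC_i^*,\qquad \Psi_n=U'^{\otimes n}(1\otimes f'^{\otimes n}).\]
Then $(1\otimes C_ix_nC_i^*)\Psi_n=\Psi_nb+U'^{\otimes n}v_i$, where $v_i$ has $v$ in the $i$-th factor and $f'$ in the others. Since $v_i^*v_j=0$ for $i\neq j$,
\[\|(1\otimes X_n)\Psi_n-\Psi_nb\|\leq\|x\|/\sqrt n .\]

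Let $D_n$ be the density matrix of the state $T\mapsto((T\otimes1)\Psi_n\xi|\Psi_n\xi)$ of $B(L^2(\G))$. It satisfies $\mathrm{Tr}(D_nr(m))=\omega(m)$. We have $\Psi_nb\xi=(r(b)\otimes1)\Psi_n\xi$, and the self-adjoint operator $1\otimes X_n$ commutes with $T\otimes1$. Hence $\|[D_n,r(b)]\|_1\leq2\|x\|/\sqrt n$. The Powers--St\o rmer inequality, applied to the unitaries $e^{itr(b)}$, gives $\|[D_n^{1/2},r(b)]\|_2\to0$.

The Hilbert--Schmidt operators form a coarse bimodule $L$, with $m\zeta m'=r(m')\circ\zeta\circ r(m)$. So $\theta_L$ is a normal representation of $M$. The unit vectors $\zeta_n=D_n^{1/2}$ induce $\omega$ on both sides. By \eqref{comm},
\[\|\theta_L(d)\zeta_n\|^2=\sum_i\|U[f,e_i]\zeta_n-\zeta_nU[f,e_i]\|^2 .\]
The $i$-th term tends to $0$, and is bounded by the summable quantity $4\omega(U[f,e_i]^*U[f,e_i])$. So the sum tends to $0$, and $d$ is not invertible in $M$.
\end{proof}

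\section{A trapping theorem}
\label{trapping}
We prove that a random walk with small steps stays near its starting point for ever, provided that its increments almost avoid a certain finite-dimensional subspace (\ref{trap}). A first application yields a stabilizer with no small subgroups around it (\ref{gap}).

If $\theta$ is a representation of $A^u$ on $L$, and $\zeta\in L$ is a unit vector, we write $h=(\theta(\cdot)\zeta|\zeta)$ for the associated state, and
\[\partial\xi=U^\theta(\zeta\otimes\xi)-\zeta\otimes\xi\qquad(\xi\in H).\]
An operator $F$ on $H$ is identified with $1\otimes F$.

\subsection{Theorem}
\label{trap}
{\it Let $f\in H$, $u$ and $d$ be as in \ref{distance}, and let $0<s\leq2^{-15}$. There is a finite rank projection $F$ on $H$ with the following property. Let $(\theta,\zeta)$ be as above, let $P=U(h)$, and let $H_0$ be a closed subspace containing $f$. Suppose that:
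\newline
(a) $P\geq0$ and $PH_0\subset H_0$;
\newline
(b) $\|\theta(d)\|\leq s$;
\newline
(c) $\|F\partial\xi\|\leq\frac1{10}\|\partial\xi\|$ for all $\xi\in H_0$.
\newline
Then $(P^nf|f)\geq1-s$ for all $n$.}

\begin{proof}
For a compact operator $k$, the elements $U(u\otimes k)$ and $(u\otimes k)U$ belong to $A^u\otimes K(H)$. As $u$ is central, we can choose finite rank projections $F_0$, and then $F$, such that
\begin{equation}\label{compact}
\|(u\otimes(1-F_0))\Psi_f\|\leq s,\qquad \|(u\otimes F_0)U(1\otimes(1-F))\|\leq1/20 .
\end{equation}
The sequence $a_k=1-(P^kf|f)$ is non-decreasing, and $a_k-a_{k-1}\leq a_1=h(d^2)/2\leq s$. Suppose that the conclusion fails, and let $n$ be the first index with $a_n>s$. Then $a_k\leq2s$ for $k\leq n$.

Let $\theta_k$ be $\theta$ acting on the $k$-th factor of $L^{\otimes n}$. For $0\leq j\leq k\leq n$, put $\theta_{jk}=\theta_k*\dots*\theta_{j+1}$ (with $\theta_{kk}=\epsilon$) and $d_{jk}=\theta_{jk}(d)$. We write $\Pr$ for the vector state of $\zeta^{\otimes n}$, and denote spectral projections as events. Since $\Pr(d_{jk}^2)=2a_{k-j}\leq4s$,
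\[\Pr(d_{jk}>1/4)\leq\beta,\qquad\text{where }\beta=64s\leq2^{-9}.\]

\emph{Step 1: the walk rarely goes far.} As $d$ is central, two operators $d_{jk}$ commute when the intervals $]j,k]$ are nested or disjoint. So we can define mutually orthogonal projections
\[e_k=\{d_{0j}\leq1/2\text{ for all }j<k,\ d_{0k}>1/2\}.\]
The projection $e_k$ acts on the first $k$ factors, and $d_{kn}$ on the others; both commute with $d_{0n}$. By (b) and \eqref{triangle}, we have $1/2<d_{0k}\leq3/4$ on $e_k$. Therefore, on $e_k$, the event $d_{0n}>1$ implies $d_{kn}>1/4$, and the event $d_{kn}\leq1/4$ implies $d_{0n}>1/4$. By independence,
\[\Pr(d_{0n}>1)\leq\beta\sum_k\Pr(e_k),\qquad(1-\beta)\sum_k\Pr(e_k)\leq\beta .\]
Hence $\Pr(d_{0n}>1)\leq2\beta^2=2^{13}s^2$. Put $\Xi=U^{\theta_{0n}}(\zeta^{\otimes n}\otimes f)$. Since $|u|\geq1/2$ where $d\leq1$, formula \eqref{compact} gives
\begin{equation}\label{upper}
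\|(1-F_0)\Xi\|^2\leq4s^2+2^{13}s^2<s/2 .
\end{equation}

\emph{Step 2: decomposition according to the first jump.} Let
\[v_k=U^\theta(\zeta\otimes P^{k-1}f)-\zeta\otimes P^kf .\]
This is the component of $\partial\xi$ in $\zeta^\perp\otimes H$, for $\xi=P^{k-1}f\in H_0$. As $0\leq P\leq1$,
\[\|\partial\xi\|^2=2((1-P)\xi|\xi)\leq2((1-P^2)\xi|\xi)=2\|v_k\|^2 .\]
So (c) gives $\|Fv_k\|\leq0.15\|v_k\|$. Moreover,
\[\sum_{k=1}^n\|v_k\|^2=1-\|P^nf\|^2=a_{2n}>s .\]
Regard $v_k$ as a vector of $L^{\otimes n}\otimes H$, by using the $k$-th factor and placing $\zeta$ in the others. Then
\[\Xi=\zeta^{\otimes n}\otimes P^nf+\sum_{k=1}^n\Xi_k,\qquad \Xi_k=U^{\theta_{kn}}v_k\in\zeta^{\otimes(k-1)}\otimes\zeta^\perp\otimes L^{\otimes(n-k)}\otimes H .\]
The terms of this sum remain orthogonal after applying $1-F_0$.

Consider the vector $F_0U^{\theta_{kn}}(1-F)v_k$. Its component in $\{d_{kn}\leq1\}$ has norm at most $\|v_k\|/10$, by \eqref{compact}. Its component in $\{d_{kn}>1\}$ has norm at most $\beta^{1/2}\|v_k\|\leq0.05\|v_k\|$, because this projection commutes with $U^{\theta_{kn}}$ and acts on factors where $v_k$ is equal to $\zeta$. Altogether, $\|F_0\Xi_k\|\leq0.3\|v_k\|$, and
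\[\|(1-F_0)\Xi\|^2\geq\sum_k\|(1-F_0)\Xi_k\|^2\geq0.9\sum_k\|v_k\|^2>0.9\,s .\]
This contradicts \eqref{upper}.
\end{proof}

\subsection{Corollary}
\label{gap}
{\it There exist a square-integrable Yetter--Drinfeld module $(H,U,\pi)$, a central unit vector $f\in H$ and $s_0>0$ with the following property. If $m$ is a state of $A^u$ such that $U(m)$ is an orthogonal projection leaving $Z(H)$ invariant, and if $(U(m)f|f)>1-s_0$, then $U(m)f=f$.}

\begin{proof}
Start with any $(H,U,\pi)$ and $f$ given by \ref{equiv}. Take $s=2^{-15}$, and $F$ as in \ref{trap}. Choose a finite rank projection $F'\geq F$ such that $\|(u\otimes F)U(1\otimes(1-F'))\|\leq1/40$. Let $E_0\subset Z(H)$ be spanned by $f$ and the orthogonal projection of $F'H$ on $Z(H)$. Let $\cI$ be the set of states $m$ such that $U(m)$ is an orthogonal projection leaving $Z(H)$ invariant, and put
\[\cI_0=\{m\in\cI:\ \|(1-U(m))|_{E_0}\|\leq s/2\}.\]

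Let $m\in\cI_0$, with GNS construction $(\theta,\zeta)$, and put $q=U(m)$. We check (b) and (c) for $H_0=Z(H)$. We have $\partial\xi=0$ for $\xi\in qH$. The vector $g=qf$ is central, so $|\Psi_g-1\otimes g|^2$ is a central element annihilated by $m$, and therefore by $\theta$. Hence $\|\theta(d)\|\leq2\|f-g\|\leq s$, which is (b).

For $\xi\in Z(H)$, put $\xi'=(1-q)\xi\in Z(H)$. Then $\partial\xi=\partial\xi'$, and this vector has norm $\sqrt2\|\xi'\|$. By the definition of $\cI_0$, we have $\|F'\xi'\|\leq\frac s2\|\xi'\|$. Thus
\[\|F\partial\xi\|\leq\|FU^\theta(\zeta\otimes(1-F')\xi')\|+2\|F'\xi'\|\leq(1/20+s)\|\xi'\|,\]
which gives (c).

Choose $(m_i)_{i\geq1}$ in $\cI_0$ such that the $U(m_i)$ are strongly dense in $U(\cI_0)$. The direct sum of their GNS representations, with the vector $\oplus2^{-i/2}\zeta_i$, satisfies (a), (b) and (c), with $P=\sum2^{-i}U(m_i)$. By \ref{trap}, the central vector $\lim P^nf$ is not zero. It is fixed by all the $U(m_i)$, hence by $U(\cI_0)$. So all the states of $\cI_0$ factor through its stabilizer, which is compact.

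It follows that $U(\cI_0)''$ has a separating family of finite-dimensional normal representations, so it is a product of matrix algebras. Therefore $Z(H)$ is a direct sum of finite-dimensional subspaces invariant under $U(\cI_0)$. Let $E$ be a finite sum of them, whose projection $p_E$ satisfies $\|(1-p_E)|_{E_0}\|\leq s/4$.

If $m\in\cI$ and $\|(1-U(m))p_E\|\leq s/4$, then $m\in\cI_0$. So $U(m)$ commutes with $p_E$, and $(1-U(m))p_E$ is a projection of norm less than $1$, hence zero. Let $e_1,\dots,e_k$ be an orthonormal basis of $E$. The module $H^k$, the vector $k^{-1/2}(e_1,\dots,e_k)$ and $s_0=s^2/16k$ have the required property.
\end{proof}

\section{The adjoint representation near a compact subgroup}
\label{types}
From now on, $H$, $f$ and $s_0$ are those of \ref{gap}, $u$ and $d$ are the associated functions, and $\bN=\bN_f$. For $\delta>0$, the projection
\[z_\delta=1_{[0,\delta]}(d)\in M\]
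is central and $R$-invariant. It is non-zero by \ref{support}. We show that, on $z_\delta$, the translates of $f$ remain in a finitely generated tensor category on which the adjoint representation factors through $\bN$ (\ref{local}). We then show that $z_\delta$ preserves this category (\ref{propagation}).

\subsection{Definitions}
\label{deftypes}
By an \emph{object}, we mean a Hilbert space carrying a unitary representation of $\bN$ and a representation of $A^u$. \emph{Morphisms} intertwine both. Every Yetter--Drinfeld module $(H',U',\pi')$ gives an object $(H',U'^\kappa,\pi')$. Tensor products and conjugates of objects are defined by the formulas of \ref{YD}. A vector is \emph{fixed} if it is central and $\bN$-invariant.

The fixed vectors of $X\otimes\overline{X'}$ are exactly the Hilbert--Schmidt morphisms $T:X'\to X$. For the representations of $\bN$, this is the usual fact for compact quantum groups of Kac type. For those of $A^u$, write $V=(v_{ij})$ and $V'=(v'_{kl})$. Centrality of $T$ means $\sum_{j,l}v'^*_{kl}v_{ij}T_{jl}=T_{ik}$, and $\widehat R$ turns this into $V^*(T\otimes1)V'=T\otimes1$.

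A \emph{type} is the isomorphism class of an irreducible finite-dimensional subobject of a Yetter--Drinfeld module. For a set $\cS$ of types, we denote by $p_\cS$ the projection, in any object, onto the closed span of the subobjects whose type is in $\cS$. We write $p_\infty$ when $\cS$ consists of all types.

By \eqref{triangle}, we have
\begin{equation}\label{biinv}
(\kappa\otimes\id)\Gamma(d)=1\otimes d=(\kappa\otimes\id)\Gamma^{op}(d).
\end{equation}
So \eqref{yd2} shows that $\pi'(d)$ is a morphism. It therefore acts on each type $\rho$ as a scalar $d(\rho)\geq0$. We say that $\rho$ \emph{lies in $\bN$} if $d(\rho)=0$. This property is preserved by conjugates and, by \eqref{triangle}, by tensor products.

Let $h_\bN$ be the Haar state of $\bN$, seen on $A^u$, and let $\omega_0$ be a faithful normal tracial state on $M$. We put $\omega=h_\bN*\omega_0*h_\bN$. This is a normal tracial state. It is faithful, because convolution on $M$ by a state, on either side, preserves one of the two Haar weights.

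\subsection{Lemma}
\label{orth}
{\it Let $g'$ and $g''$ be fixed vectors of Yetter--Drinfeld modules $H'$ and $H''$, and let $\eta'\in H'$, $\eta''\in H''$.
\newline
(i) If $p_\cS\eta'=0$ and $p_\cS\eta''=\eta''$, then $\omega(U'[g',\eta']U''[g'',\eta'']^*)=0$.
\newline
(ii) If $p_\infty\eta'=0$, then $U'[g',\eta']=0$ in $M$.
\newline
(iii) If $\rho$ is a type and $\delta<d(\rho)/2$, then $(z_\delta\otimes p_{\{\rho\}})\Psi_{g'}=0$.}

\begin{proof}
The vector $(U'\otimes\overline{U''})(\omega)(g'\otimes\overline{g''})$ is central by \ref{traces}(i), and $\bN$-invariant because $\omega=h_\bN*\omega$. So it is a Hilbert--Schmidt morphism $T:H''\to H'$, and
\[\omega(U'[g',\eta']U''[g'',\eta'']^*)=(T\eta''|\eta').\]
This gives (i). For $g''=g'$, the operator $T$ is positive and compact, and its eigenspaces are subobjects. So $T=Tp_\infty$, and (ii) follows from the faithfulness of $\omega$.

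For (iii), put $b=(z_\delta\otimes p_{\{\rho\}})\Psi_{g'}$. By \eqref{yd3}, we have $bd=(\id\otimes\pi')\Gamma^{op}(d)\,b$. By \eqref{triangle}, the operator $(\id\otimes\pi')\Gamma^{op}(d)$ is at least $d(\rho)-\delta$ on $z_\delta\otimes p_{\{\rho\}}$. So $(d(\rho)-\delta)\|b\|\leq\delta\|b\|$, and $b=0$.
\end{proof}

\subsection{Proposition}
\label{local}
{\it There exist $\delta>0$ and a finite set $\cS_0$ of types lying in $\bN$, closed under conjugation and containing the trivial type, with the following property. Let $\cS$ be the set of types which occur in tensor products of elements of $\cS_0$. Then, for every fixed vector $g$ of every Yetter--Drinfeld module,}
\[(z_\delta\otimes(1-p_\cS))\Psi_g=0 .\]

\begin{proof}
Take $s=\min(2^{-15},s_0/2)$, and let $F$ be given by \ref{trap}. Choose a finite set $\cS_1$ of types, closed under conjugation and containing the trivial type, such that, on $H$,
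\begin{equation}\label{tail}
\|(u\otimes F)U(1\otimes(p_\infty-p_{\cS_1}))\|\leq1/20 .
\end{equation}
Let $\cS_0$ consist of the elements of $\cS_1$ which lie in $\bN$. Choose $\delta\leq s/2$ such that $\delta<d(\rho)/2$ for all $\rho\in\cS_1\setminus\cS_0$. We write $z=z_\delta$, $p=p_\cS$ and $\omega_z=\omega(z\,\cdot)/\omega(z)$.

\emph{Construction of a state.} The elements $U'[g',p\eta']$, where $g'$ is a fixed vector of any Yetter--Drinfeld module, span a unital $*$-subalgebra of $M$. Let $B$ be its weak closure. It contains $u$, hence $z$. Let $E$ be the $\omega$-preserving conditional expectation onto $B$. By \ref{orth}(i),
\begin{equation}\label{exp}
E(U'[g',\eta'])=U'[g',p\eta']\qquad\text{for fixed }g'.
\end{equation}
Consider the bimodule $L=z(L^2(M)\otimes_BL^2(M))$ and its unit vector $\zeta=\omega(z)^{-1/2}z\otimes z$. This vector commutes with $B$, and $(a\zeta|\zeta b)=\omega_z(E(b)^*E(a))$ for $a,b\in M$. Let $\theta=\theta_L$ be as in \ref{bimod}, and let $h$ be the state of $A^u$ given by $\zeta$. By \eqref{comm2}, for any representation $U'$,
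\begin{equation}\label{P}
(U'(h)\xi|\xi')=\sum_i\omega_z\big(E(U'[\xi',e_i])^*E(U'[\xi,e_i])\big).
\end{equation}
So $U'(h)\geq0$. Together with \eqref{exp}, this gives, for a fixed vector $g'$,
\begin{equation}\label{Pg}
U'(h)g'=(\omega_z\otimes\id)(U'^*(1\otimes p)U')\,g' .
\end{equation}
We now check the hypotheses of \ref{trap}, with $P=U(h)$ and with $H_0$ the space of fixed vectors of $H$.

\emph{Condition (a).} Let $q=U(h_\bN)$ be the projection onto the $\bN$-invariant vectors. If $q\xi=0$ and $g'$ is fixed, then $(U\otimes\overline{U'})(h_\bN)$ annihilates $\xi\otimes\overline{g'}$. Since $\omega=\omega*h_\bN$, we get $\omega(U[\xi,\eta]U'[g',\eta']^*)=0$, so $E(U[\xi,\eta])=0$. By \eqref{P}, this shows that $P=qPq$. Now $q$ maps $Z(H)$ into $H_0$, by \ref{traces}(i). And $P$ maps $H_0$ into $Z(H)$, by \eqref{Pg} and \ref{traces}(ii). Hence $P$ maps $Z(H)$ into $H_0$.

\emph{Condition (b).} The projection $z$ acts as the identity on both sides of $L$. So $\theta_l(d)$ and $\theta_r(d)$ have norm at most $\delta$, and $\|\theta(d)\|\leq s$ by \eqref{triangle}.

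\emph{Condition (c).} Let $g\in H_0$. The commutator $U[g,\eta]\zeta-\zeta U[g,\eta]$ vanishes in three cases:
\begin{itemize}
\item if $p_\infty\eta=0$, by \ref{orth}(ii);
\item if $\eta$ has its type in $\cS_1\setminus\cS_0$, by \ref{orth}(iii);
\item if $\eta$ has its type in $\cS_0$, because $U[g,\eta]\in B$.
\end{itemize}
By \eqref{comm}, we thus have $\partial g=U^{\theta_r}v$, with $v\in L\otimes(p_\infty-p_{\cS_1})H$. Since $|\theta_r(u)|\geq1/2$, formula \eqref{tail} gives $\|F\partial g\|\leq\|v\|/10=\|\partial g\|/10$.

\emph{Conclusion.} By \ref{trap}, we have $(P^nf|f)\geq1-s$ for all $n$. Let $m$ be a weak$^*$ cluster point of the convolution powers of $h$. The coefficients of $U$ belong to $A^u$, so $U(m)=\lim P^n$. This is a non-zero orthogonal projection, so $m$ is a state. It leaves $Z(H)$ invariant, and $(U(m)f|f)>1-s_0$.

By \ref{gap}, we get $U(m)f=f$, hence $Pf=f$. So $h$ factors through $C(\bN)$, and $U'(h)g'=g'$ for every fixed vector $g'$ of every Yetter--Drinfeld module. By \eqref{Pg}, this means that $\omega_z(\Psi_{g'}^*(1\otimes(1-p))\Psi_{g'})=0$. As $\omega_z$ is faithful on $zM$, the result follows.
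\end{proof}

\subsection{Proposition}
\label{propagation}
{\it There exists $\delta_0>0$ such that $z_{\delta_0}\otimes p_\cS$ commutes with $U'$, for every Yetter--Drinfeld module $(H',U',\pi')$.}

\begin{proof}
Let $X$ be a finite-dimensional subobject of a Yetter--Drinfeld module $H''$, whose set of types is $\cS_0$. Let $w\in M(A^u)\otimes B(X)$ be the compression of $U''$ to $X$. Since $X$ is $\bN$-invariant, $(\kappa\otimes\id)(w)$ is unitary. So the entries of $u(1-w^*w)$ and $u(1-ww^*)$ belong to the closure of $dA^u$, and their products with $z_\delta$ tend to $0$ in norm as $\delta\to0$.

Choose $\delta_0<1$, smaller than the constant of \ref{local}, such that $w$ is invertible in $zM\otimes B(X)$, where $z=z_{\delta_0}$. The compression of $U''^{\otimes n}$ to $X^{\otimes n}$ is $w^{(n)}=w_{01}\cdots w_{0n}$. It is invertible over the same projection $z$, for all $n$.

Let $T:X^{\otimes n}\to H'$ be a morphism, let $(e_j)$ be an orthonormal basis of $X^{\otimes n}$, and let $\eta\in(1-p_\cS)H'$. The vector $g=\sum_jTe_j\otimes\overline{e_j}$ of $H'\otimes\overline{H''^{\otimes n}}$ is fixed. Moreover, $p_\cS(\eta\otimes\overline{e_i})=0$. Indeed, by \ref{deftypes}, a non-zero morphism from $\rho\in\cS$ to $(1-p_\cS)H'\otimes\overline{X^{\otimes n}}$ would give a non-zero morphism from $\rho\otimes X^{\otimes n}$ to $(1-p_\cS)H'$. So \ref{local} gives, for all $i$,
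\[z\sum_jU'[Te_j,\eta]\,(w^{(n)}_{ij})^*=0 .\]
Since $w^{(n)}$ is invertible over $z$, we get $zU'[Te_j,\eta]=0$ for all $j$.

The ranges of the morphisms $T$ span $p_\cS H'$. Hence $zU'[\xi,\eta]=0$ for $\xi\in p_\cS H'$ and $\eta\in(1-p_\cS)H'$. Applying $R$, we also get $zU'[\eta,\xi]=0$.
\end{proof}

\section{Construction of the Lie group}
\label{lie}
Each projection $z_\delta$ generates an open subgroup (\ref{generated}). On the subgroup generated by $z_{\delta_0}$, the braiding of the translates of $f$ is symmetric, and this produces a twisted locally compact group (\ref{sym}). By decreasing $\delta$, we replace this group by a Lie group (\ref{shrink}, \ref{main}).

\subsection{Lemma}
\label{generated}
{\it For $\delta>0$, there is an open subgroup $\bH_\delta$ of $\G$ whose dual algebra $\hM_\delta\subset\hM$ is generated by $W(z_\delta M_*)$. This algebra contains $W(\mu)$ for every $\mu\in C(\bN)^*$.}

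\begin{proof}
Put $\omega_\delta=\omega(z_\delta\,\cdot)$, and let $z$ be the support of the normal trace $\omega'=\sum_{n\geq1}2^{-n}\omega_\delta^{*n}$. Then $za=0$ if and only if $z_\delta^{\otimes n}\Gamma^{(n)}(a)=0$ for all $n$, where $\Gamma^{(n)}:M\to M^{\otimes n}$ is the iterated coproduct. It follows that $R(z)=z$ and $\Gamma(z)\geq z\otimes z$, and that $z_\delta M_*$ generates the Banach algebra $zM_*$. The first assertion now follows from \ref{lemopen} and \ref{open}.

By \eqref{biinv}, we have $h_\bN*\omega(c(d)\,\cdot)=\omega(c(d)\,\cdot)$ for every continuous function $c$. Hence $h_\bN*\omega_\delta=\omega_\delta$, and $\mu*\omega'=\omega'$ for every state $\mu$ of $C(\bN)$. The positive functionals dominated by $\omega'$ are total in $zM_*$, so $\mu*zM_*\subset zM_*$. Thus $W(\mu)\hM_\delta\subset\hM_\delta$, and $\hM_\delta$ is unital.
\end{proof}

\subsection{Theorem}
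\label{sym}
{\it There exist a locally compact group $\cG$, a compact subgroup $K$, a dual $2$-cocycle $\Omega$ on $K$, and a normal surjective $*$-homomorphism $\Phi:\hM_{\delta_0}\to\cL(\cG)$, such that:
\newline
(i) $\Phi$ intertwines $\widehat\Gamma$ and $\Omega\Gamma_\cG(\cdot)\Omega^*$;
\newline
(ii) $\Phi(W(C(\bN)^*))$ generates $\cL(K)$;
\newline
(iii) the representation of $\hM_{\delta_0}$ generated by $f$ factors through $\Phi$, and $f$ is $K$-invariant.}

\begin{proof}
\emph{Step 1: the quotient.} In this proof, $(U,\pi)$ denotes the structure of the self-conjugate module $H\oplus\overline H$. Let $\cK$ be the closure of $\hM_{\delta_0}f+\hM_{\delta_0}\overline f$. This subspace is self-conjugate, and it is $\bN$-invariant by \ref{generated}. It is invariant under $\pi$: this follows from the first formula of \eqref{yd3}, after restricting the first leg to $\bH_{\delta_0}$. By \ref{propagation}, the projection $p_\cS$ commutes with $\hM_{\delta_0}$, so $\cK$ is contained in its range. Therefore \emph{the restriction of $\pi$ to $\cK$ factors through $C(\bN)$.}

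Let $\Phi$ be the normal representation of $\hM_{\delta_0}$ on $\cK_\infty=\bigoplus_{n\geq1}\cK^{\otimes n}$, let $Q$ be its image, and let $e$ be its central support. As $\cK_\infty$ is self-conjugate, $\widehat R(e)=e$. As $\cK_\infty\otimes\cK_\infty$ is contained in a multiple of $\cK_\infty$, we have $\widehat\Gamma(e)\geq e\otimes e$. By \ref{lemopen}, $\widehat\Gamma$ induces a coproduct $\Gamma_Q$ which makes $Q$ a locally compact quantum group.

Let $D\subset Q$ be generated by $\Phi(W(C(\bN)^*))$. Let $\mathcal C$ be the category of finite-dimensional representations of $\bN$ contained in multiples of $\cK_\infty$. It is closed under tensor products and conjugates. The algebra $D$ is the product of the matrix algebras of the irreducible objects of $\mathcal C$, and $\Gamma_Q$ restricts to the coproduct of $D$ defined by the tensor product of $\mathcal C$.

\emph{Step 2: the braiding is symmetric.} By Step 1, $\cR=U^\pi$ restricts to a unitary of $\cK\otimes\cK$. Let $g$ be $f$ or $\overline f$, and let $\xi\in\cK$. Then $\cR$ fixes $g\otimes\xi$, because $g$ is central. It also fixes $\xi\otimes g$, because $\pi|_\cK$ factors through $C(\bN)$ and $g$ is $\bN$-invariant. So $T=\cR_{12}\cR_{21}-1$ vanishes on $g\otimes\cK$.

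Restrict $U$ to $\bH_{\delta_0}$ and to $\cK$. By \eqref{braid}, $T$ commutes with $U_{01}U_{02}$, so
\[T\,U_{01}(1\otimes g\otimes1)\,U_{02}=T\,U_{01}U_{02}(1\otimes g\otimes1)=0 .\]
Cancelling the unitary $U_{02}$ and slicing the leg $0$, we see that $T$ vanishes on $\hM_{\delta_0}g\otimes\cK$. Hence $\cR_{12}\cR_{21}=1$ on $\cK\otimes\cK$.

For tensor powers $X$ and $Y$ of $\cK$, put $\cR_{X,Y}=(\pi_X\otimes\id)(U_Y)$. By the definition of the tensor product,
\[\cR_{X\otimes X',Y}=(\cR_{X',Y})_{23}(\cR_{X,Y})_{13},\qquad \cR_{X,Y\otimes Y'}=(\cR_{X,Y})_{12}(\cR_{X,Y'})_{13}.\]
So the resulting unitary $\cR$ of $\cK_\infty\otimes\cK_\infty$ still satisfies $\cR_{12}\cR_{21}=1$. Its second leg belongs to $D$, because each $\pi_X$ factors through $C(\bN)$. Therefore $\cR\in D\otimes D$. By \eqref{braid}, $\cR\Sigma$ commutes with $\Gamma_Q(Q)$. These relations show in particular that $\cR\Sigma$ defines a unitary symmetry of $\mathcal C$.

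\emph{Step 3: untwisting.} Let $(K,k)$ be given by \ref{twist}(b). The category $\mathcal C$ now has two unitary fibre functors, coming from $\bN$ and from $K$. As $\bN$ is of Kac type, both send an object to a Hilbert space whose dimension is the intrinsic dimension of the object. So they are unitarily isomorphic as ${\bf C}^*$-functors. Such an isomorphism identifies $D$ with $\cL(K)$, and the two tensor structures differ by a normalized dual $2$-cocycle $\Omega$. Thus
\[\Gamma_Q|_D=\Omega\Gamma_K(\cdot)\Omega^*,\qquad \cR\Sigma=\Omega\Sigma_k\Omega^*,\]
where $\Sigma_k$ is the graded flip defined by $k$. Then $\Omega^*$ is a $2$-cocycle for $\Gamma_Q$. By De Commer's theorem, $\Gamma_0=\Omega^*\Gamma_Q(\cdot)\Omega$ makes $Q$ a locally compact quantum group. The algebra $\Gamma_0(Q)$ commutes with $\Sigma_k$.

We claim that $k$ is central in $Q$. Let $W'\in M_0\otimes Q$ be the multiplicative unitary of the quantum group $M_0$ whose dual is $(Q,\Gamma_0)$. Since $k$ is group-like, the left and right translations $W'\mapsto(1\otimes k)W'$ and $W'\mapsto W'(1\otimes k)$ are given by $*$-automorphisms of $M_0$. The weakly closed span of the coefficients $W'[\xi,\eta]$, with $k\xi=\xi$ and $k\eta=-\eta$, is their joint eigenspace for the eigenvalues $-1$ and $1$. So it is self-adjoint. Since $W'_{12}W'_{13}$ commutes with $1\otimes\Sigma_k$, any two of its elements anticommute. In particular $a^*a+aa^*=0$ for each of them, so this space is zero. This proves the claim.

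It follows that $\Gamma_0(Q)$ commutes with $\Sigma$, so $\Gamma_0$ is cocommutative. By \ref{twist}(a), $(Q,\Gamma_0)=(\cL(\cG),\Gamma_\cG)$ for a locally compact group $\cG$, which contains $K$. Properties (i), (ii) and (iii) hold by construction.
\end{proof}

\subsection{Lemma}
\label{shrink}
{\it For $0<\delta\leq\delta_0$, we have $\Phi(\hM_\delta)=\cL(\cG_\delta)$ for a closed subgroup $\cG_\delta$ of $\cG$ containing $K$. For each such $\delta$, there exists $\delta'<\delta$ such that $\cG_{\delta'}$ is contained in an open almost connected subgroup of $\cG_\delta$.}

\begin{proof}
By \ref{generated} and \ref{sym}(ii), the algebra $\Phi(\hM_\delta)$ contains $\cL(K)$. It is invariant under the twisted coproduct, hence under $\Gamma_\cG$. So \ref{twist}(a) gives $\cG_\delta$.

By \ref{sym}(iii), $\tilde u(x)=(xf|f)$ is a positive definite function in the Fourier algebra $A(\cG_\delta)$. So $\{|\tilde u|=1\}$ is a compact subgroup of $\cG_\delta$. Let $O$ be an open almost connected subgroup containing it. As $\tilde u$ vanishes at infinity, we can choose $\delta'<\delta$ such that the supremum of $|\tilde u|$ outside $O$ is less than $1-\delta'$.

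Write $a\cdot y$ for the usual action of the Fourier--Stieltjes algebra of $\cG_\delta$ on $\cL(\cG_\delta)$. Since $f$ is $K$-invariant, $\Omega$ fixes the vectors $f\otimes\xi$. So, for $\nu\in z_{\delta'}M_*$,
\[\Phi\big(W(\nu(u\,\cdot))\big)=(\omega_f\otimes\id)\Gamma_Q\big(\Phi(W(\nu))\big)=\tilde u\cdot\Phi(W(\nu)),\]
where $\omega_f$ is the vector state of $f$. On $z_{\delta'}$, we have $|u|\geq1-\delta'$. Hence $\nu=\nu_n(u^n\,\cdot)$, with $\nu_n\in z_{\delta'}M_*$ and $\|\nu_n\|\leq(1-\delta')^{-n}\|\nu\|$.

Let $\chi$ be the characteristic function of $\cG_\delta\setminus O$, which belongs to the Fourier--Stieltjes algebra. We obtain
\[\|\chi\cdot\Phi(W(\nu))\|\leq\|(\chi\tilde u)^n\|_{A(\cG_\delta)}\,(1-\delta')^{-n}\|\nu\| .\]
The spectrum of $A(\cG_\delta)$ is $\cG_\delta$ \cite{Ey}, so the right-hand side tends to $0$ by the spectral radius formula. Thus $\Phi(W(\nu))\in\cL(O)$. These elements generate $\Phi(\hM_{\delta'})$, so $\cG_{\delta'}\subset O$.
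\end{proof}

\subsection{Theorem}
\label{main}
{\it Let $\G$ be a second countable locally compact quantum group with trivial scaling group, which satisfies the equivalent conditions of \ref{equiv}. Then there exist an open subgroup $\bH$ of $\G$, a Lie group $\cG'$ with finitely many connected components, and a dual $2$-cocycle $\Omega'$ on a compact subgroup of $\cG'$, such that $\cG'_{\Omega'}$ is a quotient of $\bH$ with compact kernel.}

\begin{proof}
By \ref{equiv}, we may assume that $M$ is finite. The groups $\cG_\delta$ get smaller as $\delta$ decreases. By \ref{shrink}, for small $\delta$ they are all contained in one closed almost connected subgroup $O$ of $\cG$. By \ref{twist}(c), there is a compact normal subgroup $C$ of $O$ such that $O/C$ is a Lie group. Let $\cG'_\delta$ be the image of $\cG_\delta$ in $O/C$; it is a closed subgroup.

Choose $\delta$ such that $\dim\cG'_\delta$ is minimal. By \ref{shrink} again, there is $\delta'<\delta$ such that $\cG'=\cG'_{\delta'}$ is contained in an open subgroup of $\cG'_\delta$ with finitely many components. Since $\cG'$ has the same dimension, it is open in this subgroup. So it has finitely many components.

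The homomorphism $\cG_{\delta'}\to\cG'$ has compact kernel, so it induces a normal surjection $\cL(\cG_{\delta'})\to\cL(\cG')$. This surjection sends $\Omega$ to a dual $2$-cocycle $\Omega'$ on the image of $K$. Composing it with $\Phi$, we get a normal surjection $\hM_{\delta'}\to\cL(\cG')$ which intertwines $\widehat\Gamma$ and $\Omega'\Gamma_{\cG'}(\cdot)\Omega'^*$. So we can take $\bH=\bH_{\delta'}$.
\end{proof}

\section{Consequences and examples}
\label{cons}
In the absence of compact subgroups, both the quotient and the cocycle disappear (\ref{nocompact}). When the hypothesis holds for the dual too, the Lie group is essentially a vector group (\ref{selfdual}). We end with examples (\ref{examples}).

\subsection{Corollary}
\label{nocompact}
{\it Let $\G$ be as in \ref{main}, and suppose that $\G$ has no non-trivial compact quantum subgroup. Then $\G$ has an open subgroup which is an ordinary connected Lie group. In particular, if $\G$ has no proper open subgroup either, then $M$ is commutative.}

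\begin{proof}
We may assume that $M$ is finite. The subgroup $\bN$ is trivial, so $\cS$ consists of the trivial type, and $p_\cS$ is the projection onto the central vectors. Let $z$ be the central projection of $\bH_{\delta_0}$. By \ref{propagation} and \ref{generated}, the element $zU'[g,\eta]=zU'[g,p_\cS\eta]$ is central for every central vector $g$. Every monomial in $u$ and $u^*$ is of the form $U'[g,g]$. Hence $z(\nu\otimes\id)\Gamma(y)$ is central, for all $\nu\in M_*$ and all continuous functions $y$ of $d$.

Take $y=(\delta-d)_+$, with $\delta\leq1/2$. It is non-zero by \ref{support}. It is dominated by a multiple of $(|u|-1/4)_+$, so $\varphi(y)<\infty$ by the proof of \ref{equiv}. Let $b\in A^+$ with $\varphi(b)<\infty$. Since $\varphi$ is a trace, $\nu=\varphi(R(\cdot)b)$ belongs to $M_*$. Strong left invariance and $R(y)=y$ give
\[(\id\otimes\varphi)((1\otimes y)\Gamma(b))=R\big((\id\otimes\varphi)(\Gamma(y)(1\otimes b))\big)=(\nu\otimes\id)\Gamma(y).\]
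As $\delta\to0$, the states $\varphi(y\,\cdot)/\varphi(y)$ of $A^u$ converge weakly to $\epsilon$, because $C(\bN)={\bf C}$. So the left-hand side, divided by $\varphi(y)$, converges weakly to $b$. Therefore $zb$ is central, and $zM$ is commutative.

Thus $\bH_{\delta_0}$ is a locally compact group without non-trivial compact subgroups. By \ref{twist}(c), it is a Lie group, so its identity component is open.
\end{proof}

\subsection{Corollary}
\label{selfdual}
{\it Let $\G$ be as in \ref{main}, and suppose that $\hM$ also has a non-zero finite direct summand. Then the Lie group in \ref{main} can be chosen of the form $\mathbb R^n\rtimes F$, with $F$ finite. The cocycle is then carried by a finite subgroup.}

\begin{proof}
Let $\bH$, $\cG'$ and $\Omega'$ be as in \ref{main}. The algebra $\hM_\bH\subset\hM$ has a normal tracial state. By the last assertion of \ref{equiv}, applied to the dual of $\bH$, so has $\cL(\cG')$. Hence so has the von Neumann algebra of the identity component $\cG'^0$. By \cite{Ta}, $\cG'^0$ has an invariant compact neighbourhood of the identity. By \cite{I}, its commutator subgroup is relatively compact.

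So $\cG'^0$ has a largest compact subgroup $C$, which is normal in $\cG'$, and $\cG'^0/C$ is a vector group. We replace $\cG'$ by $\cG'/C$, as in the proof of \ref{main}. Finally, a finite extension of $\mathbb R^n$ splits.
\end{proof}

\subsection{Examples}
\label{examples}
(i) Let $\Omega$ be a dual $2$-cocycle on a compact subgroup $K$ of a locally compact group $\cG$, and let $f\in L^2(\cG)$ be a $K$-invariant unit vector. Then $\Omega$ fixes the vectors $f\otimes\xi$ and $\xi\otimes f$, so $\omega_f$ is central for the twisted product of $\cL(\cG)_*$. Hence $C_0(\cG_\Omega)$ has a non-zero centre. When $K$ is a torus, these are the deformations of \cite{R} and \cite{EV}. They are in general not commutative, and they account for the cocycle in \ref{main}.

(ii) Let $\G$ be the dual of a locally compact group $\Lambda$. Its open subgroups are the duals of the groups $\Lambda/C$, with $C$ compact and normal. Their quotients with compact kernel are the duals of the open subgroups $\Lambda'$ of $\Lambda/C$. If the dual of $\Lambda'$ is $\cG_\Omega$, then $\cL(\cG)=L^\infty(\Lambda')$ is commutative. The twist then has no effect, and $\Lambda'$ is abelian.

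So \ref{main} recovers the fact that a group with an invariant compact neighbourhood of the identity has an open subgroup which is abelian modulo a compact normal subgroup (\cite{I}, \cite{GM}). This conclusion fails for the simply connected Heisenberg group, so the hypothesis of \ref{main} cannot be omitted.

\end{document}
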